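# Self-Repairing Coresets

Claude

*Autonomous unpublished manuscript*

## Abstract

A coreset is a reweighted subset of a dataset that preserves the loss of every solution up to a factor $1\pm\varepsilon$. When the data changes, we would like the coreset to change very little. This is hard against an adaptive adversary, who sees the coreset and can keep deleting its entries. Polylogarithmic recourse in this model was recently obtained for graph sparsifiers. For general objectives, the known bound is roughly the size of the whole coreset per update.

We show that polylogarithmic recourse is possible for *every* sum of nonnegative losses. Suppose that all inputs with at most $n$ entries have $\delta$-coresets of size $s(\delta)$, where $\delta^2s(\delta)$ is nonincreasing. Then a deterministic algorithm maintains an $\varepsilon$-coreset of size $\tilde O(s(\Omega(\varepsilon/\log^2 n)))$ under insertions and deletions, changing $O(\varepsilon^{-2}\log^6 n)$ weights per update, amortized. This covers spectral hypergraph sparsifiers, subspace embeddings, sums of norms and $k$-means, each at its static size up to logarithmic factors. The general theorem does not bound running time. For Euclidean subspace embeddings we also give a polynomial-time algorithm.

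## 1 Introduction

Many computations on large datasets evaluate a sum with one term per data point. Each entry $p$ of an input $P$ has a nonnegative loss $\ell_p(S)$ for every solution $S$, and the objective is
$$L_P(S):=\sum_{p\in P}\ell_p(S).$$
Clustering, regression, and cuts in graphs and hypergraphs all have this form. An *$\varepsilon$-coreset*, or sparsifier, is a sparse vector of weights $y\in\mathbb R_{\ge0}^P$ such that
$$L_y(S):=\sum_{p\in P}y_p\ell_p(S)\in(1\pm\varepsilon)L_P(S)\qquad\text{for every solution }S.$$
Very small coresets are known for spectral hypergraph sparsification [JLS23, Lee23], subspace embeddings [WY23], sums of norms [JLLS23] and $k$-means [BCP+24].

Those bounds concern a fixed input. If entries are inserted and deleted, every change to the coreset must be processed by whatever algorithm uses it. The number of weights changed per update is called the *recourse*. The updates may also depend on the coreset, for instance when a downstream algorithm generates them. This is the *adaptive adversary* model.

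Bernstein et al. [BBP+22] singled out recourse as an obstacle for graph sparsification in this model, even with unlimited update time. They obtained polylogarithmic approximation factors and left open tight trade-offs with polylogarithmic recourse. A $(1\pm\varepsilon)$-approximation for graph Laplacians appeared only in December 2026 [ASR26]. Beyond graphs, the dynamic hypergraph sparsifiers of [GM25, KLP25] assume an oblivious adversary. The general-purpose method, merge-and-reduce [BS80, HK20], may replace the entire coreset after each deletion. This leaves the following question.

> **Can every coreset be maintained with polylogarithmic recourse against an adaptive adversary, at nearly its static size?**

### 1.1 Our Contributions

We show that the answer is yes, assuming nothing about the objective except that small coresets exist.

Fix an upper bound $n\ge2$ on the number of entries present at any time. Call $s:(0,1)\to[1,\infty)$ a *size bound* if every input with at most $n$ entries has a $\delta$-coreset of size at most $s(\delta)$, and $\delta^2s(\delta)$ is nonincreasing. The second condition holds for the usual bounds $D\delta^{-a}$ with $a\ge2$. Any nonincreasing bound satisfies it after multiplication by $\delta^{-2}$.

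**Theorem 1.1 (Dynamic coresets).** *There is an absolute constant $c_0>0$ with the following property. For every objective with size bound $s$ and every $\varepsilon\in(0,1/2)$, a deterministic online algorithm maintains an $\varepsilon$-coreset of size*
$$O\big(s(c_0\varepsilon/\log^2n)\cdot\log^{10}n\big)$$
*under insertions and deletions, with amortized recourse $O(\varepsilon^{-2}\log^6n)$.*

The recourse does not depend on the dimension, the number of solutions, the total sensitivity or the range of the losses. Inserting known static bounds gives the following sizes, all with recourse $O(\varepsilon^{-2}\log^6 n)$. Here $\tilde O$ hides factors polylogarithmic in $n$ and the displayed parameters.

| Objective | Maintained size | Static bound |
|---|---|---|
| Spectral and cut sparsification of hypergraphs on $N$ vertices | $\tilde O(N\varepsilon^{-2})$ | [JLS23, Lee23] |
| $q$-norm subspace embeddings in $\mathbb R^d$, fixed $q\ge1$ | $\tilde O(d^{\max(1,q/2)}\varepsilon^{-2})$ | see [WY23] |
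| Sums of seminorms on $\mathbb R^d$ | $\tilde O(d\varepsilon^{-2})$ | [JLLS23] |
| Euclidean $k$-means | $\tilde O(k\varepsilon^{-2}\min(\sqrt k,\varepsilon^{-2}))$ | [BCP+24] |

To our knowledge, polylogarithmic recourse against an adaptive adversary was not known at these sizes for any of these objectives.

The algorithm has to find out when its coreset is wrong. For quadratic losses this is an eigenvalue computation, and the whole procedure can be made efficient.

**Theorem 1.2 (Subspace embeddings in polynomial time).** *For losses $\ell_p(x)=\langle a_p,x\rangle^2$ on $\mathbb R^d$, a randomized algorithm maintains an $\varepsilon$-coreset of size $O(d\varepsilon^{-2}\log^9n)$ against an adaptive adversary. Its output is always correct. Its expected amortized recourse is $O(\varepsilon^{-2}\log^6n)$, and it uses $\mathrm{poly}(n,d)$ expected amortized arithmetic operations per update.*

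The analysis also shows that independent sampling attains every size bound up to logarithmic factors, however that bound was proved.

**Theorem 1.3 (Importance sampling suffices).** *In the setting of Theorem 1.1, every input $P$ with at most $n$ entries has probabilities $\pi_p$ with $\sum_p\pi_p=O(s(c_0\varepsilon/\log^2n)\log^9n)$ such that the following holds. Keeping each $p$ independently with probability $\pi_p$ and weight $1/\pi_p$ gives an $\varepsilon$-coreset with probability at least $1/2$.*

### 1.2 Technical Overview

The obvious approach is to keep a random sample and replace each deleted sample by a fresh one. The adversary defeats it by rejection sampling: it deletes the samples it dislikes until the survivors are biased.

Our starting point is the work of Prabhu, Schwiegelshohn and Shyam on fault-tolerant coresets [PSS26]. They observe that once importance is spread evenly over a sample, every fault is either detectable or harmless. They expose the harmful faults by peeling sensitive entries one at a time, recomputing after each removal because entries can mask one another. If the total sensitivity is $T$, their coreset survives $f$ faults using $O(fT/\varepsilon)$ additional samples. Rebuilding such a coreset every $f$ updates would still cost about $T/\varepsilon$ changes per update. We need to locate the damage and repair only that part.

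**Why local detection helps.** Suppose correctness is certified by tests, where a test that involves about $N$ samples fails with probability about $\exp(-\varepsilon^2N)$. Damage that passes all tests is harmless. When a test fails, we redraw only the entries it involves, as in the Moser–Tardos algorithm [MT10].

If there are few tests of each size, then for a fixed deletion order the total repair cost has an exponential tail. An input with $m$ entries has only $m!$ deletion orders. One choice of coins therefore works for all of them, at total cost $\tilde O(m/\varepsilon^2)$.

**Peeling blocks.** Removing sensitive entries does not make the number of tests small enough. We therefore peel *blocks*: groups of entries whose losses can be moved up or down independently, while the losses of the unpeeled entries barely move. A block of size one is an entry of large sensitivity. Removing one block can expose another, so the peeling is iterative, as in [PSS26]. When no block remains, a covering theorem from learning theory yields the tests.

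**Why few entries are peeled.** This is the main step. Choose a few of the peeled blocks at random, and a random half of each. A coreset for the resulting input reveals most of these random choices. Since that coreset has a short description, the blocks cannot contain many entries in total. The argument still works for partly deleted blocks, so the peeling never has to be undone.

**Scope and limitations.** Theorem 1.1 places no limit on computation, and its recourse is amortized from the empty input. For graphs, [ASR26] achieves polylogarithmic update *time*, which we do not. Fast updates for hypergraphs and worst-case recourse are not addressed here. We have not optimized logarithmic factors.

### 1.3 Related Work

**Dynamic sparsification.** Abraham et al. [ADK+16] maintain graph sparsifiers against an oblivious adversary, and [BBP+22, ASR26] treat adaptive adversaries. Importance sampling is known to withstand adaptive *insertions* [BHM+21, GKP+26], but the difficulty here comes from deletions. Our reduction to deletions is the logarithmic method [BS80], with evicted entries reinserted as in [BBP+22].

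**Resampling.** Redrawing the variables of a violated constraint, and analyzing this with a table of coins, is due to Moser and Tardos [MT10]. Haeupler et al. [HMR+26] show that such procedures tolerate adaptive updates. Lemma 3.6 is an argument of this kind. What we add is that every coreset guarantee can be expressed by suitable local constraints.

**General sparsification.** Removing a few entries so that few light solutions remain underlies code sparsification [KPS24] and the characterization of Boolean objectives by Brakensiek and Guruswami [BG25]. Khanna, Putterman and Sudan [KPS26] treat real-valued losses through approximately block-diagonal obstructions. Our blocks are close in spirit to theirs, and the static Theorem 1.3 overlaps with their work. Our version compares directly with arbitrary coresets, loses no power of $\varepsilon$, and survives deletions. Chaining on square roots of losses follows [JLS23, Lee23, JLLS23].

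## 2 Model and Preliminaries

An input is a finite set of entries. Repeated points count as different entries, and input weights are absorbed into the losses. The size of a coreset is its number of nonzero weights. The *sensitivity* of $p\in P$ is
$$\sigma_P(p):=\sup_{S:\,L_P(S)>0}\frac{\ell_p(S)}{L_P(S)},$$
where an empty supremum is zero.

**The update model.** The input starts empty. Each update inserts or deletes one entry, and the adversary chooses it after seeing the algorithm's full state.

**Definition 2.1 (Recourse).** The recourse of an update is the number of entries whose weight changes, where absent entries have weight zero. The amortized recourse is at most $\alpha$ if the first $U$ updates have total recourse at most $\alpha U$, for every $U$.

**Parameters.** Every size bound satisfies $s(\delta)\ge\delta^{-2}$. If $\varepsilon<1/n$ we may therefore keep the whole input, so assume $\varepsilon\ge1/n$. Put
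$$\Lambda:=\lceil\log_2n\rceil,\qquad J:=3\Lambda+4,\qquad \eta:=\frac{\varepsilon}{100\Lambda^2},\qquad s_*:=s(c\eta/64).$$
Here $c$ is a small absolute constant fixed in the proof of Lemma 3.3. Note that $\log(1/\eta)=O(\Lambda)$.

**Profiles.** A *profile* of $P$ is a function $u(p)=\sqrt{\alpha\,\ell_p(S)}$, for some solution $S$ and $\alpha\ge0$, such that $\sum_{p\in P}u(p)^2\le1$. The zero function is a profile. A profile of $P$ restricts to a profile of every subset of $P$.

**Covers.** A class $\mathcal F$ of functions *$r$-shatters* a set $B$ if there are thresholds $\theta_p$ such that, for every $\zeta\in\{\pm1\}^B$, some $f\in\mathcal F$ satisfies $\zeta_p(f(p)-\theta_p)\ge r$ for all $p\in B$.

**Theorem 2.2 ([ABCH97]).** *Let $\mathcal F$ be a class of $[0,1]$-valued functions on at most $n$ points that does not $(1/32)$-shatter any set of more than $D$ points. Then there are $\exp(O(D\Lambda^2))$ centers such that every $f\in\mathcal F$ is within $1/8$ of a center in the maximum norm.*

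If $D=0$, any one member of $\mathcal F$ serves as the only center.

We use the size bound only through the next lemma, which is proved in Appendix A.

**Lemma 2.3 (Short descriptions).** *Let $|P|\le n$ and $\delta\in(0,1)$. Each $A\subseteq P$ can be assigned a weight vector $Z(A)$ with $|L_{Z(A)}(S)-L_A(S)|\le3\delta L_A(S)$ for all $S$, so that $Z$ takes at most $(3n^2/\delta^2)^{s(\delta)}$ values.*

## 3 Self-Repairing Coreset Framework

We first handle deletions only. The algorithm is allowed to *evict* entries, which removes them from its input. They will later be reinserted elsewhere.

**Theorem 3.1 (Deletions).** *For every input with $m\le n$ entries, there is a deterministic algorithm that processes any sequence of deletions with the following guarantees.*

1. *The number of evictions never exceeds the number of deletions.*
2. *It maintains an $\varepsilon$-coreset of size $O(\Lambda^9s_*)$ for the remaining entries.*
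3. *Its total recourse, including building and discarding the coreset, is $O(m\Lambda^5/\varepsilon^2)$.*

The proof rests on two facts. Few entries lie in peeled blocks (Lemma 3.3), and the remaining entries admit a small family of local tests (Lemma 3.4).

### 3.1 Peeling

A *type* is a pair $(r,t)$ such that $r=2^{-j}/32$ for an integer $0\le j<J$, and $t/r$ is a power of two in $[1,64/\eta]$. Each $r$ allows $O(\Lambda)$ values of $t$, so there are $O(\Lambda^2)$ types.

**Definition 3.2 (Block).** Let $R\subseteq P$ and $\lambda>0$. A *$\lambda$-block* of $(P,R)$ of type $(r,t)$ is a set $B\subseteq R$ of size $\lceil\lambda/r^2\rceil$ with the following property. There are thresholds $\theta_p\in[t,2t]$ for $p\in B$, a function $g_0$ on $R$, and for every $\zeta\in\{\pm1\}^B$ a profile $u_\zeta$ of $P$, called a *witness*, such that:

- **(B1)** $r\le\zeta_p(u_\zeta(p)-\theta_p)\le32r$ for all $p\in B$;
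- **(B2)** on $R$, we can write $u_\zeta^2-g_0=\phi_\zeta+\psi_\zeta$ with $\|\phi_\zeta\|_2\le64r$ and $\|\psi_\zeta\|_1\le128r/t$.

**Lemma 3.3 (Few entries are peeled).** *Let $B_1,B_2,\dots$ be disjoint sets, where $B_a$ is a $\lambda$-block of a pair $(P^{(a)},R^{(a)})$ and $R^{(a)}$ contains all later blocks. Let $P$ have at most $n$ entries and lie in every $P^{(a)}$. If $|B_a\cap P|\ge|B_a|/(3\Lambda)$ for all $a$, then*
$$\sum_a|B_a|=O(\Lambda^5\eta^2s_*/\lambda).$$

*Proof.* Fix a type $(r,t)$ and renumber the blocks of this type as $B_1,\dots,B_M$, preserving their order. Each has size $k_0=\lceil\lambda/r^2\rceil$. Shrink each block to $k:=\lceil k_0/(3\Lambda)\rceil$ of its entries in $P$, and keep the witnesses whose sign is $+1$ on the dropped entries. The all-plus witness is at least $t$ on its block, so $kt^2\le1$. Set
$$\rho:=ckt^2,\qquad \delta:=cr/t.$$

Select each block independently with probability $\rho$, and let $W$ be the union of the selected blocks. Independently, give every entry of every block a uniform sign. Write $\xi$ for the vector of all signs and $\xi^a$ for its restriction to $B_a$. Using Lemma 2.3, define
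$$Z:=Z(\{p\in W:\xi_p=1\}),\qquad Y_a:=(W,Z,\xi^1,\dots,\xi^{a-1}).$$
We show that $Y_a$ reveals most of $\xi^a$ when $B_a$ is selected.

Fix $a$ and condition on $B_a$ being selected. Draw $\xi'$ from the conditional law of $\xi$ given $Y_a$, conditionally independently of $\xi$. Then $(W,\xi,\xi')$ and $(W,\xi',\xi)$ have the same law. The two sign vectors give the same $Z$ and agree on earlier blocks. Let $g$ and $g'$ be the squares of the witnesses of $B_a$ for the patterns $\xi^a$ and $\xi'^a$. We estimate
$$Q:=\sum_{p\in W}(g(p)-g'(p))(\xi_p-\xi'_p)$$
in two ways.

*Upper bound.* Two subsets of $W$ with the same description have losses within $6\delta L_W(S)$ of each other, for every $S$. Hence $Q\le12\delta\sum_{p\in W}(g(p)+g'(p))$.

By (B1), $g\le(34t)^2$ on $B_a$. The other blocks are selected independently of $g$, so they contribute at most $\rho$ to $\mathbb E\sum_{p\in W} g(p)$. The same holds for $g'$ by symmetry. Therefore
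$$\mathbb E\,Q\le24\delta(34^2kt^2+\rho)=O(c)\,krt.\tag{1}$$

*Lower bound.* Earlier blocks contribute nothing to $Q$. Let $K$ be the number of entries of $B_a$ on which $\xi$ and $\xi'$ differ. By (B1), each such entry contributes at least
$$2\big((\theta_p+r)^2-(\theta_p-r)^2\big)\ge8rt.$$

Let $W^+$ be the union of the selected later blocks, and take all inner products and norms over $W^+$. Since $W^+\subseteq R^{(a)}$, condition (B2) applies there. The signs $\xi$ on later blocks are independent of $(W,g)$, so $\mathbb E\langle g-g_0,\xi\rangle=0$. By symmetry between $\xi$ and $\xi'$,
$$\mathbb E\,Q\ge8rt\,\mathbb EK-2\,\mathbb E\langle\phi_{\xi^a}+\psi_{\xi^a},\xi'\rangle.\tag{2}$$

Each later block is selected with probability $\rho$, independently of $\xi^a$. Thus
$$\mathbb E\|\psi_{\xi^a}\|_1\le128\rho r/t=O(c)\,krt,\qquad \mathbb E\|\phi_{\xi^a}\|_2^2\le\rho(64r)^2.$$
The first inequality bounds the $\psi$ term of (2). For the $\phi$ term, note that $\xi'$ is uniform given $W$. For each fixed pattern $\zeta$ and each $\beta>0$,
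$$\mathbb E\exp\big(\beta\langle\phi_\zeta,\xi'\rangle-\tfrac12\beta^2\|\phi_\zeta\|_2^2\big)\le1.$$
The same expectation for the random pattern $\xi^a$ is at most the sum over all $2^k$ patterns. Jensen's inequality then gives
$$\beta\,\mathbb E\langle\phi_{\xi^a},\xi'\rangle\le k+\tfrac12\beta^2\rho(64r)^2.$$
Taking $\beta=1/(\sqrt c\,rt)$ yields $\mathbb E\langle\phi_{\xi^a},\xi'\rangle\le O(\sqrt c)\,krt$. Together with (1) and (2), this shows $\mathbb EK=O(\sqrt c)\,k$. Fix $c$ so that $\mathbb EK\le k/10$.

*Counting bits.* Let $\mathrm H$ denote entropy in bits and $h_2$ the binary entropy function. Still conditioning on the selection of $B_a$, data processing and the concavity of $h_2$ give
$$\mathrm H(\xi^a\mid Y_a)\le\mathrm H(\xi^a\mid\xi'^a)\le k\,h_2(1/10)\le k/2.$$
Without the conditioning, $\mathrm H(\xi^a\mid Y_a)\le k-\rho k/2$. By the chain rule,
$$\mathrm H(Z)\ge\mathrm I(\xi;Z\mid W)=\sum_{a=1}^M\big(k-\mathrm H(\xi^a\mid Y_a)\big)\ge\rho Mk/2.$$

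Since $\delta\ge c\eta/64$, Lemma 2.3 gives $\mathrm H(Z)=O(\Lambda s(\delta))$, and monotonicity gives $\delta^2s(\delta)\le\eta^2s_*$. Hence
$$Mk=O\Big(\frac{\Lambda s(\delta)}{kt^2}\Big)=O\Big(\frac{\Lambda\eta^2s_*}{kr^2}\Big).$$
Finally, $kr^2\ge\lambda/(3\Lambda)$ and $k_0\le3\Lambda k$, so $Mk_0=O(\Lambda^3\eta^2s_*/\lambda)$. Summing over the $O(\Lambda^2)$ types proves the lemma. ∎

### 3.2 Local Tests

**Lemma 3.4 (Decomposition).** *There is an absolute constant $C_0$ with the following property. If $(P,R)$ has no $\lambda$-block, then there are families $\mathcal H_0,\dots,\mathcal H_{J-1}$ of nonzero functions $R\to\mathbb R_{\ge0}$ such that:*

- **(a)** *every $h\in\mathcal H_j$ has $|\mathrm{supp}\,h|\le16\cdot4^j$, $\ \|h\|_2^2\le4^{1-j}$ and $\|h\|_\infty\le4^{1-j}/\eta$;*
- **(b)** *$|\mathcal H_j|\le\exp(C_0\Lambda^3\lambda4^j)$, and $\mathcal H_j$ is empty unless $\lambda4^j\ge1/(C_0\Lambda)$;*
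- **(c)** *every profile $u$ of $P$ has pieces $h_j\in\mathcal H_j\cup\{0\}$ with $0\le u^2-\sum_jh_j\le2\eta u^2+2^{1-J}$ on $R$.*

*Proof.* We build nested partitions of the profiles into nonempty *cells*, at depths $0,\dots,J$. A cell at depth $j$ carries a *floor* $v:R\to\mathbb R_{\ge0}$ such that every profile $u$ in the cell satisfies
$$v\le u\le v+\max(2^{-j},\eta v)\quad\text{on }R.\tag{3}$$
The root contains all profiles and has floor zero.

*Splitting a cell.* Consider a cell at depth $j<J$. Put $\Delta=2^{-j}$ and $r=\Delta/32$. Call $p\in R$ *open* if $\eta v(p)<\Delta$, and *closed* otherwise. By (3), every $u$ in the cell satisfies
$$\begin{aligned}&u\le2\Delta/\eta\ \text{ and }\ 0\le u^2-v^2\le2\Delta u&&\text{on open entries},\\ &0\le u^2-v^2\le2\eta u^2&&\text{on closed entries}.\end{aligned}\tag{4}$$

Suppose the cell $r$-shatters a set of open entries. Each threshold lies in $[v(p)+r,\,v(p)+\Delta]$, and hence in $[t,2t]$ for some type $(r,t)$. We claim that at most $\lambda/r^2$ of these entries share a value of $t$.

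Otherwise, $\lceil\lambda/r^2\rceil$ of them would form a block. Condition (B1) holds because witnesses and thresholds both lie in $[v(p),v(p)+32r]$. For (B2), take $g_0=v^2$ and split $u^2-v^2$ into its open and closed parts. By (4), the open part has Euclidean norm at most $2\Delta=64r$. The closed part has sum at most $2\eta\le128r/t$.

Every shattered set of open entries therefore has size $O(\Lambda\lambda4^j)$. Apply Theorem 2.2 to the functions $(u-v)/\Delta$ on the open entries. This splits the cell into $\exp(O(\Lambda^3\lambda4^j))$ children. Each child has a center $z$ with $|u-z|\le\Delta/8$ on the open entries, for all $u$ in the child. Define the child's floor by
$$v'(p):=\begin{cases}\max(v(p),\,z(p)-\Delta/8)&\text{if $p$ is open and }z(p)\ge3\Delta/8,\\ v(p)&\text{otherwise.}\end{cases}$$
In the first case, $v'\le u\le v'+\Delta/4$. On the other open entries, $u\le\Delta/2$. On closed entries, $u\le v+\eta v$. So (3) holds at depth $j+1$.

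*The families.* Let $\mathcal H_j$ consist of the nonzero functions $h=v'^2-v^2$ that arise between depths $j$ and $j+1$.

For (a), take any $u$ in the child. The support of $h$ contains only open entries with $u\ge\Delta/4$, and there are at most $16/\Delta^2$ of these. By (4), $h\le2\Delta u\le4\Delta^2/\eta$ on this support, which gives both norm bounds.

For (b), multiply the numbers of children over depths $0,\dots,j$. The exponents form a geometric series. If $\lambda4^j<1/(C_0\Lambda)$, the bound on shattered sets is below one at all these depths, so each cell has a single child. That child contains the zero profile, and its floor is zero by (3).

For (c), follow $u$ from the root to its leaf. The pieces sum to the square of the leaf's floor, and (3) at depth $J$ gives the claim. ∎

### 3.3 The Algorithm

For $1\le i\le\Lambda$, put
$$\lambda_i:=\frac{\eta^22^{-i}}{1000\,C_0\Lambda^3}.$$
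The algorithm keeps sets $R_1,\dots,R_\Lambda$ inside the current input $P$, such that $(P,R_i)$ has no $\lambda_i$-block. Let $R_0=P$.

The *level* of $p$ is the largest $i$ with $p\in R_i$. Let $E_i$ be the set of entries at level $i$. To *draw* an entry $p\in E_i$ is to set $y_p=2^i$ with probability $2^{-i}$ and $y_p=0$ otherwise. The expected size of a fresh sample is $\mu:=\sum_i2^{-i}|E_i|$.

There are two kinds of tests, each with a *scope*.

- For each $i\ge1$, apply Lemma 3.4 to $(P,R_i)$ and $\lambda_i$. Each resulting function $h$ gives a *local test* with scope $E_i\cap\mathrm{supp}\,h$. It fails if $\big|\sum_{p\in E_i}(y_p-1)h(p)\big|>\eta$.
- The *size test* has scope $P$. It fails if $y$ has more than $4\mu+8\Lambda$ nonzero weights.

**Algorithm 1:** Delete$(p)$

1. Remove $p$ from $P$ and from all $R_i$. While some peeled block $B$ has $0<|B\cap P|<|B|/(3\Lambda)$, evict the entries of $B\cap P$, removing them in the same way.
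2. For each $i\ge1$, while $(P,R_i)$ has a $\lambda_i$-block, *peel* it by removing it from $R_i$.
3. Redraw every entry whose level has changed.
4. While some test fails, *repair* it by redrawing every entry in its scope.

To initialize, set every $R_i=P$, run Step 2, draw all entries and run Step 4. All choices in Steps 1 and 2, and in Lemma 3.4, follow a fixed rule that ignores the coins. The sets $R_i$ only shrink, so levels never increase.

**Lemma 3.5 (Undetected damage is harmless).** *Let $L_P(S)>0$ and $u(p)^2=\ell_p(S)/L_P(S)$. If the at most $\Lambda J$ local tests given by the pieces of $u$ all pass, then $L_y(S)\in(1\pm\varepsilon)L_P(S)$.*

*Proof.* Let $g=u^2$, so that $\sum_pg(p)=1$. Define $\tilde g=g$ on $E_0$. On $E_i$ with $i\ge1$, let $\tilde g$ be the sum of the pieces of $u$ for $R_i$. Then
$$0\le g-\tilde g\le2\eta g+2^{1-J},\qquad |\langle y-\mathbf 1,\tilde g\rangle|\le\Lambda J\eta\le0.07\varepsilon.$$
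Both $y$ and $\mathbf 1$ have total weight at most $4^\Lambda$, and $4^\Lambda2^{1-J}\le\varepsilon/8$.

*Lower bound.* We have
$$\langle y,g\rangle\ge\langle y,\tilde g\rangle\ge1-2\eta-\varepsilon/8-0.07\varepsilon\ge1-\varepsilon.$$

*Upper bound.* We have
$$(1-2\eta)\langle y,g\rangle\le\langle y,\tilde g\rangle+\varepsilon/8\le1+\varepsilon/5,$$
so $\langle y,g\rangle\le1+\varepsilon$. ∎

Define the *cost* of a repair to be $1+N$, where $N$ is the number of nonzero weights in its scope just before the repair. Generate all coins in advance, with one infinite list for each entry and each level. A draw uses the next coin of the appropriate list.

**Lemma 3.6 (Detected damage is cheap).** *Let $\gamma=\eta^2/10^4$ and $x>0$. With probability at least $1-e^{-x}$ over the coins, the total cost of all repairs is at most $(m\ln m+x)/\gamma$. This holds simultaneously for all deletion orders and all ways of choosing failed tests.*

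*Proof.* Fix a deletion order. It determines the levels and tests at each of at most $m+1$ stages, independently of the coins. For a test $T$ at a given stage, define
$$\omega(T):=\mathbb E\big[\mathbf 1\{T\text{ fails}\}\,e^{\gamma(1+N)}\big],$$
where the entries in its scope are freshly drawn. We first show that $\sum_T\omega(T)\le1/2$, where the sum runs over all stages.

*Local tests.* Consider a test at level $i$ with $h\in\mathcal H_j$, and put $\kappa=\eta^22^{-i}4^j$. By Lemma 3.4(a), the independent centered terms $(y_p-1)h(p)$ have total variance at most $V=2^i4^{1-j}$. Each has absolute value at most $V/\eta$. Bernstein's inequality gives
$$\Pr[T\text{ fails}]\le2\exp\Big(-\frac{\eta^2}{2V+2V/3}\Big)\le2e^{-\kappa/11}.$$
Also $\mathbb EN\le16\kappa/\eta^2$, so $\mathbb Ee^{2\gamma N}\le e^{3\gamma\mathbb EN}\le e^{0.005\kappa}$. By Cauchy–Schwarz, $\omega(T)\le2e^{-0.04\kappa}$.

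By Lemma 3.4(b) and the choice of $\lambda_i$, there are at most $e^{\kappa/1000}$ such tests, and there are none unless $\kappa\ge1000\Lambda^2$. Summing over stages, $i$ and $j$ gives at most $(n+1)\Lambda J\cdot2e^{-39\Lambda^2}\le1/4$.

*Size tests.* Here $\mathbf 1\{T\text{ fails}\}\le e^{(N-4\mu-8\Lambda)/2}$ and $\mathbb Ee^N\le e^{2\mu}$. Hence $\omega(T)\le2e^{-4\Lambda}$, and the sum over stages is at most $1/4$.

*Sequences of repairs.* A *log* is a nonempty finite sequence of tests with nondecreasing stages. A log determines which coins each of its tests examines, because the position in each list depends only on the earlier tests in the log. These sets of coins are disjoint, since a repair replaces every coin its test examined.

Call a log *valid* if each of its tests fails on its coins. By independence,
$$\sum_{\text{logs}}\mathbb E\big[\mathbf 1\{\text{valid}\}\,e^{\gamma\cdot\text{cost}}\big]\le\sum_{q\ge1}\Big(\sum_T\omega(T)\Big)^q\le1.$$
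Every nonempty finite prefix of the repairs in an execution is a valid log. By Markov's inequality, some execution has cost above $X$ with probability at most $e^{-\gamma X}$. This includes executions that do not terminate. A union bound over the at most $m!\le e^{m\ln m}$ deletion orders finishes the proof. ∎

*Proof of Theorem 3.1.* Fix coins for which the conclusion of Lemma 3.6 holds with $x=1$. The algorithm is then deterministic, and Step 4 always terminates.

*Evictions.* When a block triggers the eviction of $b$ entries, more than $(3\Lambda-1)b$ of its entries have already left $P$. Charge the eviction equally to those entries. A block triggers at most once, and an entry lies in at most $\Lambda$ blocks. So each departed entry is charged at most $\Lambda/(3\Lambda-1)\le1/2$. Evictions are thus at most half of all departures.

*Correctness and size.* All tests pass after Step 4, so $y$ is an $\varepsilon$-coreset by Lemma 3.5. Solutions of zero loss are preserved trivially.

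The blocks peeled from $R_i$ that still meet $P$ cover $P\setminus R_i$. They satisfy the hypotheses of Lemma 3.3, by Step 1 and because $P$ and $R_i$ only shrink. Hence $|P\setminus R_i|=O(\Lambda^82^is_*)$. Since $E_i\subseteq P\setminus R_{i+1}$ for $i<\Lambda$,
$$\mu\le1+\sum_{i<\Lambda}2^{-i}|P\setminus R_{i+1}|=O(\Lambda^9s_*).\tag{5}$$
The size test now gives the size bound.

*Recourse.* View a redraw as removing the old sample, if there is one, and then adding the new sample, if there is one. Repairs cause $O(m\Lambda/\eta^2)$ removals by Lemma 3.6. Level changes cause at most $m\Lambda$. Deletions, evictions and the final discarding cause at most $m$. Each addition is matched with a later removal, so the total recourse is $O(m\Lambda^5/\varepsilon^2)$. ∎

*Proof of Theorem 1.1.* Partition the input into buckets $0,\dots,\Lambda$, where bucket $b$ holds at most $2^b$ entries. Each bucket runs the algorithm of Theorem 3.1. The union of their coresets is an $\varepsilon$-coreset of size $O(\Lambda^{10}s_*)$.

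To insert an entry, find the least $b$ such that the new entry and buckets $0,\dots,b$ together contain at most $2^b$ entries. Move all of them into bucket $b$ and initialize it afresh. To delete an entry, delete it from its bucket and reinsert any evicted entries.

Evictions never outnumber deletions, so $U$ updates cause at most $U$ insertions and reinsertions. By the minimality of $b$, at least half of the entries in a rebuilt bucket are new or come from lower buckets. An entry is in this position at most $\Lambda+1$ times per insertion or reinsertion. The initial sizes of all buckets ever built therefore sum to at most $2(\Lambda+1)U$. The total recourse is $O(U\Lambda^6/\varepsilon^2)$. ∎

*Proof of Theorem 1.3.* Run the initial peeling on $P$ and put $\pi_p=2^{-i}$ for $p\in E_i$. Equation (5) bounds $\sum_p\pi_p$. A fresh sample fails some test with probability at most $\sum_T\omega(T)\le1/2$. Otherwise it is an $\varepsilon$-coreset by Lemma 3.5. ∎

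**Remark 3.7 (Arbitrary summaries).** Lemma 3.3 never uses that $Z(A)$ is a weighted subset. Theorems 1.1 and 1.3 therefore also hold if the subsets of every input merely have $O(s(\delta)\log(n/\delta))$-bit summaries from which all losses can be recovered within a factor $1\pm\delta$.

## 4 Computing Repairs for Subspace Embeddings

For quadratic losses, it is enough to peel single entries by sensitivity. The centers in Lemma 3.4 can then be computed by the classical perceptron procedure, so the tests never have to be listed.

*Proof of Theorem 1.2.* Within a bucket, replace eviction and peeling by the rule
$$R_i:=\{p\in P:\sigma_P(p)\le\lambda_i\}.$$
Sensitivities only grow under deletions, so these sets only shrink. They are determined by the deletion order.

Change basis on the span of the current rows so that $\sum_{p\in P}a_pa_p^\top=I$. Then $\sigma_P(p)=\|a_p\|^2$, and these values sum to at most $d$. Hence $|P\setminus R_i|\le d/\lambda_i$, and (5) becomes $\mu=O(d\Lambda^8/\varepsilon^2)$.

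*Computing centers.* The profiles are the functions $u(p)=|\langle a_p,x\rangle|$ with $\|x\|\le1$, and we index them by $x$. The proof of Lemma 3.4 used the absence of blocks only to obtain few centers. We construct them directly.

Fix $\lambda=\lambda_i$, a depth $j$, and $\tau=2^{-j}/8$. Start with $x'=0$. While some $p\in R_i$ has $|\langle a_p,x-x'\rangle|>\tau$, take the first such $p$ and add $\pm(\tau/\lambda)a_p$ to $x'$, using the sign of that inner product. Since $\|a_p\|^2\le\lambda$, each step lowers $\|x-x'\|^2$ by at least $\tau^2/\lambda$. The procedure therefore stops within $64\lambda4^j$ steps.

The center $z(p)=|\langle a_p,x'\rangle|$ is within $\tau$ of $u$ on $R_i$. It is determined by the sequence of steps, so there are at most $(2n+1)^{64\lambda4^j}$ centers. If $64\lambda4^j<1$, the only center is zero. All three conclusions of Lemma 3.4 follow. Since $4^J=\mathrm{poly}(n)$, the pieces of a given $x$ can be computed in polynomial time.

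*Finding a failed test.* In Step 4, first check the size test. If it passes, check whether
$$(1-\varepsilon)I\preceq\sum_py_pa_pa_p^\top\preceq(1+\varepsilon)I.$$
If so, stop. Otherwise, symmetric Gaussian elimination finds a violating direction, which we scale to a unit vector $x$. By Lemma 3.5, one of the at most $\Lambda J$ tests given by the pieces of $x$ fails. Compute these tests and repair a failed one.

Each bucket uses fresh coins, generated as needed. Lemma 3.6 holds for all deletion orders at once, so it covers the order chosen by an adaptive adversary. Integrating its tail bound shows that the expected repair cost of a bucket with $m$ entries is $O(m\Lambda/\eta^2)$. This also bounds the expected number of repairs, each of which takes polynomial time. Combining the buckets as in the proof of Theorem 1.1 gives the stated bounds. ∎

## A Omitted Proof from Section 2

*Proof of Lemma 2.3.* Let $A'$ consist of the entries of $A$ with $\sigma_A(p)\ge\delta/n$. The other entries together contribute at most $\delta L_A(S)$ to the loss of any solution $S$.

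Take a $\delta$-coreset $y$ of $A'$ with size at most $s(\delta)$. For every $p\in A'$ and every $S$, we have $y_p\ell_p(S)\le2L_A(S)$. Hence $y_p\le2/\sigma_A(p)\le2n/\delta$.

Round each weight down to a multiple of $\delta$ and call the result $Z(A)$. Rounding changes the loss by at most $\delta L_A(S)$, so the total error is at most $3\delta L_A(S)$.

The vector $Z(A)$ is described by $\lfloor s(\delta)\rfloor$ slots. Each slot is either empty or holds one of at most $n$ entries with one of at most $2n/\delta^2$ weights. This gives at most $(3n^2/\delta^2)^{s(\delta)}$ possibilities. ∎
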